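# Arithmetic quantum unique ergodicity for division algebras: all degrees and all spectral parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Silberman and Venkatesh proved that non-degenerate sequences of Hecke–Maass forms equidistribute on the locally symmetric spaces attached to division algebras of prime degree over $\mathbb Q$. We remove both the non-degeneracy hypothesis and the primality hypothesis. The result holds over every number field, with any behaviour at the infinite places, and also for unitary groups of division algebras. The proof combines a power-saving bound for the mass of Hecke eigenfunctions near subvarieties with a measure rigidity theorem for a single diagonalizable element.

## 1. Introduction

### 1.1. The result

Let $k$ be a number field and let $\mathbf G$ be an algebraic group over $k$ with the following property.

> **(D)** There are a finite extension $k'/k$ and a central division algebra $D$ over $k'$, of degree $d\ge2$, such that $\mathbf G\times_k k'\simeq \mathrm{PGL}_1(D)$.

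The basic example is $\mathbf G=\mathrm{PGL}_1(D)$ with $k'=k$. The projective unitary group of a division algebra with an involution of the second kind also satisfies (D), with $[k':k]=2$.

Put $G=\prod_{v\mid\infty}G_v$, where $G_v=\mathbf G(k_v)$, and let $G^\circ$ be its identity component. Let $K_\infty\subset G$ be a maximal compact subgroup and $K_f\subset\mathbf G(\mathbb A_f)$ a compact open subgroup. The spaces
$$X=\mathbf G(k)\backslash \mathbf G(\mathbb A)/K_f,\qquad Y=X/K_\infty$$
are compact. They carry natural probability measures $dx$ and $d\mathrm{vol}$.

A *Hecke eigenfunction* is a joint eigenfunction in $L^2(X)$ of the spherical Hecke algebras at all primes outside a fixed finite set. Let $\Delta_v$ be the Laplacian of the symmetric space of $G_v$, so that $\sum_v\Delta_v$ is the Laplacian of $Y$.

**Theorem 1.** *Assume (D). Let $\psi_j\in L^2(Y)$ be Hecke eigenfunctions of norm one which are eigenfunctions of each $\Delta_v$, and whose Laplace eigenvalues tend to infinity. Then every weak-$\ast$ limit of $|\psi_j|^2d\mathrm{vol}$ is a constant multiple of $d\mathrm{vol}$ on each connected component of $Y$. In particular, if $Y$ is connected, then*
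$$\int_Y F\,|\psi_j|^2\,d\mathrm{vol}\longrightarrow\int_Y F\,d\mathrm{vol}\qquad\text{for all }F\in C(Y).$$

### 1.2. Previous results, and what is new

For $d=2$ and $k=\mathbb Q$ this is Lindenstrauss's theorem [Li], which uses the entropy bound of Bourgain–Lindenstrauss [BL]. Shem-Tov and Silberman [SS1] treated $d=2$ over all number fields, including non-compact quotients.

For $d\ge3$, Silberman and Venkatesh [SV1, SV2] proved Theorem 1 for $\mathrm{PGL}_1(D)$ when $k=\mathbb Q$, the degree $d$ is prime, and the sequence is *non-degenerate*. Non-degeneracy means that the normalized spectral parameters stay away from the walls of the Weyl chamber. The closest other results are these.

- Shem-Tov [ST] showed that the Hecke operators at one prime suffice, still for prime degree and non-degenerate sequences.
- Anantharaman and Silberman [AS] obtained a Haar component in certain non-degenerate limits, without Hecke operators.
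- Silberman [Si] constructed a microlocal lift for degenerate sequences. It may be invariant under only a one-parameter group, and [SV2, §6.3] identifies the lack of a measure classification in that setting as the obstacle.
- On hyperbolic $4$-manifolds, [SS2] reduces the problem to excluding scarring on totally geodesic hypersurfaces. De Faveri and Shem-Tov [dFS] exclude this for Pitale lifts. They record the conjecture for hyperbolic manifolds as known in dimensions $2$ and $3$.

Theorem 1 goes beyond these results in three ways.

1. **All sequences are allowed.** This is new already for compact quotients of $\mathrm{PGL}_3(\mathbb R)$.
2. **All degrees are allowed.** In composite degree there are intermediate homogeneous measures, which must be excluded.
3. **All number fields and real forms are allowed.** For example, a division algebra of degree $4$ over $\mathbb Q$ ramified at infinity gives compact quotients of real hyperbolic $5$-space. Unitary groups of division algebras give compact quotients of complex hyperbolic spaces.

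We do not treat non-compact quotients. We use Hecke operators at many primes. As in [SV2], we do not determine the relative masses of different components.

### 1.3. The two main steps

Write points of $X$ as $[g,b]$ with $g\in G$ and $b\in\mathbf G(\mathbb A_f)$. We let $G$ act on the left by $g\cdot x=xg^{-1}$. Write $x\sim y$ if $x=[g,b]$ and $y=[g,b']$ for some $g,b,b'$. This *Hecke equivalence* is preserved by $G$.

Let $\mathfrak g=\bigoplus_v\mathfrak g_v$ be the real Lie algebra of $G$. Regard $R=\mathrm{End}_k(\mathrm{Lie}\,\mathbf G)$ as a $\mathbb Q$-algebra, and fix a Euclidean norm on
$$R_\infty=R\otimes_{\mathbb Q}\mathbb R=\prod_{v\mid\infty}\mathrm{End}_{k_v}(\mathfrak g_v).$$
The adjoint representation maps $\mathbf G(k)$ to $R^\times$ and $G$ to $R_\infty^\times$. Consider the following properties of a probability measure $\mu$ on $X$.

> **(NC)** There is $c>0$ such that, for every compact $C\subset G$, every $b$, every proper real subspace $W\subset R_\infty$ and every $\delta>0$,
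> $$\mu\{[g,b]:g\in C,\ \mathrm{dist}(\mathrm{Ad}\,g,W)\le\delta\}\ll_{C,b}\delta^c .$$

> **(Rec)** Every Borel set of positive measure contains pairs $x\sim y$ with $x\neq y$ that are arbitrarily close to each other.

For a Hecke eigenfunction $f$ of norm one put $\mu_f=|f|^2dx$. Let $\mathcal M$ be the weak-$\ast$ closure of the set of all such $\mu_f$.

**Theorem 2.** *Assume (D). Every $\mu\in\mathcal M$ satisfies (NC) and (Rec).*

**Theorem 3.** *Let $\mathbf G$ be any $k$-anisotropic, absolutely simple group of adjoint type. Let $v\mid\infty$, and let $a=\exp A$, where $A\in\mathfrak g_v$ is nonzero and $\mathrm{ad}A$ is diagonalizable over $\mathbb R$. Every $a$-invariant probability measure on $X$ satisfying (NC) and (Rec) is $G^\circ$-invariant.*

Theorem 3 puts no condition on the rank of $G_v$ or on the regularity of $a$. Its key step is Lemma 7, which transfers the power saving in (NC) to the conditional measures on the full unstable leaves of $a$. A shearing argument then produces divergence in the direction of highest weight, whatever the initial displacement.

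Several ideas come from earlier work. The Diophantine step in §4 follows the lemma on subalgebras in [SV2]. The division of Hecke translates into parallel and transverse ones, and the use of a single prime above each split rational prime, come from [SS1, SS2]. There the conclusion for subvarieties is qualitative. The shearing in §6 is a version of the low entropy method of [Li, EL1], which goes back to Ratner. We use reverse martingales in the spirit of [BQ]. The comparison of conditional and global measures in Lemma 7 is in the spirit of [LY, BPS].

## 2. The amplifier

We assume (D) in §§2–4. The group $\mathbf G(k)$ then has no nontrivial unipotent elements.

Fix a $k'$-basis of $D$. For each rational prime $p$ that splits completely in $k'$, choose **one** prime $\mathfrak P$ of $k'$ above $p$, and put $\mathfrak p=\mathfrak P\cap k$. Then $k_{\mathfrak p}=k'_{\mathfrak P}=\mathbb Q_p$. For large $p$ we may identify $D_{\mathfrak P}$ with $M_d(\mathbb Q_p)$ so that the fixed basis spans $M_d(\mathbb Z_p)$. Under this identification $\mathbf G(k_{\mathfrak p})=\mathrm{PGL}_d(\mathbb Q_p)$, and $\mathrm{PGL}_d(\mathbb Z_p)$ is a direct factor of $K_f$.

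For large $Q$, let $\mathcal P_Q$ be the set of these primes $p$ in $[Q,2Q]$. By Chebotarev's theorem, $|\mathcal P_Q|\asymp Q/\log Q$.

Put $L=\mathbb Z_p^d$. For a lattice $M\subset\mathbb Q_p^d$ define $\ell(M)$ by
$$p^{\ell(M)}=[L:L\cap M]\,[M:L\cap M].$$
If $M$ has elementary divisors $p^{a_1},\dots,p^{a_d}$ relative to $L$, then $\ell(M)=\sum|a_r|$. We use two standard counts [Ma, Ch. V].

- **(C1)** The number of lattices in $\mathbb Q_p^n$ with elementary divisors $p^{a_1},\dots,p^{a_n}$ is $\ll_n p^{\sum_{r<r'}|a_r-a_{r'}|}$.
- **(C2)** Let $\mathfrak o$ be a product of at most $d$ unramified extensions of $\mathbb Z_p$. A free $\mathfrak o$-module of rank $m\le d$ has $\ll_{d,i}p^{i(m-1)}$ submodules of index $p^i$. By duality, the same bound holds for $\mathfrak o$-lattices containing it with index $p^i$.

If $M=sL$, write $[g,bM]$ for $[g,bs]$. For $j\ge1$ define
$$t_{p,j}F[g,b]=p^{-j(d-1)/2}\sum_{M\subset L,\ [L:M]=p^j}F[g,bM].$$
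The adjoint $t_{p,j}^*$ is given by the same formula with lattices $M\supset L$ of index $p^j$.

**Lemma 4.** *Let $f$ be a Hecke eigenfunction, with $t_{p,j}f=\lambda_jf$. Then $\max_{1\le j\le d}|\lambda_j|\gg_d1$.*

*Proof.* By Tamagawa's identity [Sh, Theorem 3.21], the series $1+\sum_{j\ge1}\lambda_jz^j$ is the reciprocal of a polynomial of degree $d$. Scalar matrices act trivially, so in our normalization the leading coefficient of this polynomial is $(-1)^d$. That coefficient is a universal polynomial in $\lambda_1,\dots,\lambda_d$ with no constant term. Hence these numbers cannot all be small. ∎

For $t=t_{p,j}$ with $j\le d$, each of $t$, $t^*$ and $tt^*$ has the form $F\mapsto\sum_M\omega(M)F[g,bM]$, where
$$|\omega(M)|\ll p^{-\ell(M)(d-1)/2},\qquad \omega(M)=0\ \text{ if }\ell(M)>2d. \tag{2.1}$$
For $t$ and $t^*$ this is clear, and in these two cases $\omega(L)=0$. For $tt^*$, only lattices with $[L:L\cap M]=[M:L\cap M]=p^i$ and $i\le j$ occur. The coefficient is $p^{-j(d-1)}$ times the number of sublattices of $L\cap M$ of index $p^{j-i}$. By (C2) it is $\ll p^{-i(d-1)}$, as claimed.

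Let $f$ be a Hecke eigenfunction of norm one, and let $\mathcal P\subset\mathcal P_Q$ contain at least half of $\mathcal P_Q$. By Lemma 4 there is an *amplifier*
$$\mathcal T=\sum_{p\in\mathcal P}c_p\,t_{p,j(p)},\qquad |c_p|=1,\quad 1\le j(p)\le d,$$
whose eigenvalue on $f$ is $\gg Q/\log Q$. Write
$$\mathcal T\mathcal T^*F[g,b]=\sum_{s\in\mathbf G(\mathbb A_f)/K_f}\kappa(s)F[g,bs].$$

Let $S_Q$ be the union of the cosets $s_ps_qK_f$, where $p\ne q$ lie in $\mathcal P_Q$, and $s_p,s_q$ are represented by matrices at $p,q$ with $\ell(s_pL),\ell(s_qL)\le 2d$. The set $S_Q$ is symmetric and bi-$K_f$-invariant. It does not depend on $f$, and it contains the support of $\kappa$. By (2.1) and (C1),
$$\sup|\kappa|\ll Q,\qquad |S_Q/K_f|\ll Q^{O_d(1)}. \tag{2.2}$$

If $E\subset X$ is Borel and $F=1_Ef$, then $\mu_f(E)=\langle f,F\rangle$ and $|\langle\mathcal Tf,F\rangle|\le\|\mathcal T^*F\|$. Therefore
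$$\mu_f(E)^2\ll\Big(\frac{\log Q}{Q}\Big)^2\langle\mathcal T\mathcal T^*F,F\rangle. \tag{2.3}$$

## 3. Hecke returns in a proper subalgebra

Fix a compact set $C'\subset G$ and $b\in\mathbf G(\mathbb A_f)$. Implied constants may depend on them. Changing $b$ within $bK_f$, we may assume that $b_{\mathfrak p}=1$ for all large $p$. Put
$$\mathcal G_Q=\{\gamma\in\mathbf G(k)\cap C':\ b^{-1}\gamma b\in S_Q\}.$$
By the definition of $S_Q$, in a fixed $\mathbb Q$-basis of $R$,
$$\mathrm{Ad}\,\gamma\ \text{ has coordinates of size }O(1)\text{ with common denominator}\ll Q^{4d}\qquad(\gamma\in\mathcal G_Q). \tag{3.1}$$

**Proposition 5.** *Suppose that $\Sigma\subset\mathcal G_Q$ and that $\mathrm{Ad}\,\Sigma$ generates a proper unital $\mathbb Q$-subalgebra $R'$ of $R$. Then there is $\mathcal P\subset\mathcal P_Q$, omitting $O(\log Q)$ primes, such that every amplifier formed from $\mathcal P$ satisfies*
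$$\sum_{\gamma\in\Sigma}|\kappa(b^{-1}\gamma b)|\ll Q .$$
*The implied constants are independent of $\Sigma$.*

*Proof.* Call an element of $k'$ *small* if its logarithmic Weil height is $O(\log Q)$. Use the same word for vectors and matrices with small coordinates in fixed bases. We need the following elementary facts.

- Boundedly many field operations preserve smallness.
- A root in $k'$ of a nonzero polynomial of bounded degree with small coefficients is small.
- A homogeneous linear system in boundedly many unknowns, with uniformly small coefficients, has a small basis of solutions. To see this, select independent equations and apply Cramer's rule.
- A nonzero small element is a unit at all but $O(\log Q)$ primes.

By (3.1), the elements of $\Sigma$ act on $D$, by conjugation, through small matrices.

Let $\Phi$ be the group generated by $\Sigma$. A finite-dimensional unital subalgebra contains the inverses of its invertible elements, so $\mathrm{Ad}\,\Phi\subset R'$. Let $H$ be the Zariski closure of $\Phi$ in $\mathrm{PGL}_1(D)$. Its Lie algebra $\mathfrak h$ is a $k'$-subalgebra of the Lie algebra $D_0$ of elements of reduced trace zero.

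**Case 1: $\mathfrak h=D_0$.** The adjoint representation is absolutely irreducible, so $kR'=R$ by Burnside's theorem. A nilpotent ideal of $R'$ spans a nilpotent ideal of $R$, so $R'$ is semisimple. Its centre commutes with $R$, and is therefore a subfield $k_0$ of $k$. Thus $R'$ is central simple over $k_0$ and $R'\otimes_{k_0}k\simeq R$. Since $R'\neq R$, we have $k_0\ne k$. The characteristic polynomial over $k$ of $\mathrm{Ad}\,\gamma$ has coefficients in $k_0$ for every $\gamma\in\Phi$.

At each prime of $k$ other than the chosen primes $\mathfrak p$, $p\in\mathcal P_Q$, the group $\Phi$ is relatively compact. The coefficients are therefore integral at all those primes. Each chosen $\mathfrak p$ has the same restriction to $k_0$ as some prime that was not chosen, because $p$ splits completely and $k_0\neq k$. Hence the coefficients are algebraic integers.

If $\gamma\in\Phi$ lies in a sufficiently small fixed neighbourhood of $1$ in $G$, its characteristic polynomial must then be $(z-1)^{d^2-1}$. So $\gamma$ is unipotent, and $\gamma=1$. Thus $\Phi$ is uniformly discrete and $|\Sigma|=O(1)$. The proposition follows from (2.2).

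In the remaining cases we prove the following bound for $\ell\le2d$ and for all but $O(\log Q)$ primes $p\in\mathcal P_Q$:
$$\#\{M:\ \ell(M)=\ell,\ M\text{ is homothetic to }\gamma L\text{ for some }\gamma\in\Phi\}\ll p^{\ell(d/2-1)}. \tag{3.2}$$

This suffices. Indeed, by (2.1), the lattices in (3.2) carry total weight $\ll p^{-\ell/2}$. Summing over $\ell$ gives $O(p^{-1/2})$ for $t$ and $t^*$, and $O(1)$ for $tt^*$. Each coset $b^{-1}\gamma bK_f$ arises from $O(1)$ elements $\gamma\in\mathcal G_Q$, because $\mathbf G(k)\cap bK_fb^{-1}$ is discrete in $G$. So the diagonal terms of $\mathcal T\mathcal T^*$ contribute $O(|\mathcal P|)$, and the terms with $p\neq q$ contribute $O(|\mathcal P|^2/Q)$. Both are $O(Q)$.

**Case 2: the centralizer of $\mathfrak h$ in $D$ is larger than $k'$.** The group $H$ preserves this centralizer, and $H^\circ$ acts trivially on it. So $\Phi$ acts on it through a finite group. That group has bounded order, by Minkowski's bound for finite subgroups of $\mathrm{GL}_n(\mathbb Q)$.

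Let $\Phi_0$ be the kernel of this action. It has coset representatives, and by Schreier's lemma generators, which are words of bounded length in $\Sigma^{\pm1}$. Its fixed space in $D$ therefore has a small basis, and so contains a small non-central element $\theta$. The $\Phi$-conjugates of $\theta$ form a set $\Theta$ of boundedly many small elements.

The field $k'(\theta)$ has degree $e\ge2$ over $k'$. The reduced characteristic polynomial of $\theta$ is the $m$-th power of its minimal polynomial, where $m=d/e\le d/2$. Discard the primes at which some element of $\Theta$ is not in $M_d(\mathbb Z_p)$, or at which the discriminant of the minimal polynomial is not a unit.

For a remaining $p$ and $\theta'\in\Theta$, the ring $\mathfrak o=\mathbb Z_p[\theta']$ is a product of unramified extensions of $\mathbb Z_p$. Every $\theta'$-stable lattice is free of rank $m$ over $\mathfrak o$. If $M$ is homothetic to $\gamma L$, then $L$, $M$ and $L\cap M$ are all stable under $\theta'=\gamma\theta\gamma^{-1}$. Apply (C2) first to $L\cap M\subset L$ and then to $M\supset L\cap M$. This gives $\ll p^{\ell(m-1)}$ possibilities for $M$, proving (3.2).

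**Case 3: $\mathfrak h\neq D_0$, and its centralizer is $k'$.** The associative algebra generated by $\mathfrak h$ is a division algebra. By the double centralizer theorem it is $D$. So $\mathfrak h$ acts absolutely irreducibly on the $d$-dimensional representation $V$ of $D\otimes\bar k$, and is semisimple. Over $\bar k$ write
$$\mathfrak h=\bigoplus_{i=1}^n\mathfrak h_i,\qquad V=\bigotimes_{i=1}^nV_i,\qquad d_i=\dim V_i\ge2,$$
with $\mathfrak h_i$ simple. Let $z_i$ be the order of the character by which the centre of the corresponding simply connected group acts on $V_i$. Taking determinants gives $z_i\mid d_i$.

We use a theorem of Tits ([Ti]; [KMRT, §27]). For a simply connected semisimple $k'$-group there is a homomorphism from the group of $k'$-rational characters of its centre to $\mathrm{Br}(k')$ with this property: the central character of any absolutely irreducible $k'$-representation into $\mathrm{GL}_1(D)$ is sent to $[D]$.

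It follows that the order of $[D]$ divides $\mathrm{lcm}(z_i)$. By the Albert–Brauer–Hasse–Noether theorem this order is $d=\prod d_i$. Hence $z_i=d_i$ for all $i$, and the $d_i$ are pairwise coprime.

The rank $r_i$ of $\mathfrak h_i$ is at most $d_i-1$. The centre of a simply connected simple group of rank $r_i$ has order at most $r_i+1$, with equality only in type $A$. Therefore $\mathfrak h_i=\mathfrak{sl}(V_i)$. Since $\mathfrak h\ne D_0$, we have $n\ge2$. The $\mathfrak h_i$ have distinct dimensions, so each is defined over $k'$ and preserved by $\Phi$.

Now
$$D=\bigoplus_{I\subset\{1,\dots,n\}}\ \bigotimes_{i\in I}\mathfrak h_i$$
is a sum of pairwise non-isomorphic, absolutely irreducible $\mathfrak h$-modules, each preserved by $\Phi$. The commutant of $\Phi$ in $\mathrm{End}_{k'}(D)$ therefore consists of the operators which are scalar on each summand. It is defined by small linear equations, so it has a small basis. The space $\mathfrak h_1$ is a joint eigenspace of that basis, so it has a small basis too.

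Consequently the central simple algebra $E=k'\oplus\mathfrak h_1$ and its centralizer $E'$ have small bases. Both are preserved by $\Phi$. Their degrees $m,m'\ge2$ satisfy $mm'=d$.

Discard the primes at which these bases are not integral, or at which their discriminants for the reduced trace forms of $E$ and $E'$ are not units. At a remaining prime, the orders $E_{\mathfrak P}\cap M_d(\mathbb Z_p)$ and $E'_{\mathfrak P}\cap M_d(\mathbb Z_p)$ have unit discriminant. They are therefore isomorphic to $M_m(\mathbb Z_p)$ and $M_{m'}(\mathbb Z_p)$. Their tensor product is a maximal order, hence all of $M_d(\mathbb Z_p)$. Thus $L=L_1\otimes L_2$. By Skolem–Noether, each $\gamma\in\Phi$ is represented by a pure tensor. So every lattice in (3.2) has the form $M_1\otimes M_2$.

Let $(a_r)$ and $(a'_s)$ be the exponents of the elementary divisors of $M_1$ and $M_2$, normalized by $a_1=0$. Then $\ell=\sum_{r,s}|a_r+a'_s|$, so there are $O(1)$ possibilities for these exponents. For each $s$,
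$$\sum_{r<r'}|a_r-a_{r'}|\le(m-1)\sum_r|a_r+a'_s|.$$
Averaging over $s$ bounds the left side by $(m-1)\ell/m'\le(m-1)\ell/2$. The same argument applies to $(a'_s)$. By (C1), the number of lattices is
$$\ll p^{(m+m'-2)\ell/2}\le p^{(d/2-1)\ell}.$$
This proves (3.2). ∎

## 4. Proof of Theorem 2

### 4.1. Non-concentration

It is enough to prove (NC) for the measures $\mu_f$, uniformly in $f$. The bound then passes to weak-$\ast$ limits after slightly enlarging $C$ and $\delta$. By subdividing $C$, we may assume that $g\mapsto[g,b]$ is injective on $C$. Put
$$N(W,\delta)=\{g\in C:\mathrm{dist}(\mathrm{Ad}\,g,W)\le\delta\},$$
$$m_r(\delta)=\sup_{f,\ \dim W\le r}\ \mu_f\{[g,b]:g\in N(W,\delta)\}.$$

Let $n=\dim_{\mathbb Q}R$. We show by induction on $r<n$ that $m_r(\delta)\ll\delta^{c_r}$, where $c_r>0$ depends only on $r,d,k$. For $r=0$, the set $N(0,\delta)$ is empty when $\delta$ is small.

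Let $\dim W=r\ge1$, and assume that $N=N(W,\delta)$ is nonempty. Put $Q=\delta^{-\epsilon}$, with $\epsilon>0$ to be chosen. Use the notation of §3 with $C'=CC^{-1}$. Call $\gamma\in\mathcal G_Q$ *parallel* if
$$\mathrm{dist}(\mathrm{Ad}(\gamma)w,W)\le\delta^{1/2}|w|\qquad\text{for all }w\in W,$$
where the product is taken in $R_\infty$. Let $\Sigma$ be the set of parallel elements.

*If $\epsilon$ and $\delta$ are small, then $\mathrm{Ad}\,\Sigma$ generates a proper subalgebra of $R$.* Otherwise there is a $\mathbb Q$-basis $e_1,\dots,e_n$ of $R$ consisting of words of length at most $n$ in $\mathrm{Ad}\,\Sigma$. By (3.1),
$$|\det(e_1,\dots,e_n)|\gg Q^{-4dn^2}.$$
Take $g\in N$. The vectors $e_i\mathrm{Ad}(g)$ are bounded and lie within $O(\delta^{1/2})$ of the proper subspace $W$. Their determinant is thus $O(\delta^{1/2})$. Right multiplication by $\mathrm{Ad}(g)$ has determinant bounded away from zero. This is a contradiction if $4dn^2\epsilon<1/2$ and $\delta$ is small.

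*If $\gamma$ is not parallel, then $N\cap\gamma N\subset N(W',O(\delta^{1/2}))$ for some $W'$ of dimension $r-1$.* Indeed, there is a unit linear functional $\phi$ on $R_\infty$, vanishing on $W$, such that $w\mapsto\phi(\mathrm{Ad}(\gamma)w)$ has norm greater than $\delta^{1/2}$ on $W$. Let $W_0\subset W$ be the kernel of this map. For $g\in N\cap\gamma N$, write $\mathrm{Ad}(\gamma^{-1}g)=w+O(\delta)$ with $w\in W$. Then $\phi(\mathrm{Ad}(\gamma)w)=O(\delta)$, so $w$ lies within $O(\delta^{1/2})$ of $W_0$. Take $W'=\mathrm{Ad}(\gamma)W_0$.

Choose $\mathcal P$ by Proposition 5, and form an amplifier for $f$. Let $E=\{[g,b]:g\in N\}$ and $F=1_Ef$. The point $[g,bs]$ lies in $E$ exactly when $sK_f=b^{-1}\gamma bK_f$ for some $\gamma\in\mathbf G(k)$ with $\gamma^{-1}g\in N$. Hence
$$\langle\mathcal T\mathcal T^*F,F\rangle\le\sum_{\gamma\in\mathcal G_Q}|\kappa(b^{-1}\gamma b)|\int_{N\cap\gamma N}|f[g,b]|\,|f[\gamma^{-1}g,b]|\,dg .$$
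By Cauchy–Schwarz, each integral is at most $1$. If $\gamma$ is not parallel, the integral is $\ll\delta^{c_{r-1}/4}$ by induction. Now (2.2), (2.3) and Proposition 5 give
$$\mu_f(E)^2\ll\frac{\log^2Q}{Q}+Q^{O_d(1)}\delta^{c_{r-1}/4}.$$
For sufficiently small $\epsilon$, both terms are bounded by a positive power of $\delta$. This completes the induction.

### 4.2. Recurrence

Let $\mu\in\mathcal M$, and let $B\subset X$ be compact. Suppose that every Hecke equivalence class meets $B$ in at most $n$ points. We show that $\mu(B)=0$.

Fix $Q$. For each $[g,b]$, the points $[g,bs]$ with $s\in S_Q/K_f$ are distinct, because $\mathbf G(k)$ acts freely on $G$. So at most $n$ of them lie in $B$. By compactness of $X$, there is an open set $B'\supset B$ with the same property.

Take a Hecke eigenfunction $f$ of norm one and an amplifier for it formed from $\mathcal P_Q$. Put $F=1_{B'}f$. Schur's test, the symmetry of $S_Q$ and (2.2) give $\langle\mathcal T\mathcal T^*F,F\rangle\ll nQ$. By (2.3),
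$$\mu_f(B')^2\ll n\log^2Q/Q,$$
uniformly in $f$. As $B'$ is open, the same bound holds for $\mu(B)^2$. Letting $Q\to\infty$ gives $\mu(B)=0$.

Thus every compact set of positive measure meets Hecke classes in arbitrarily many points. Inner regularity and the pigeonhole principle give (Rec). ∎

## 5. Leafwise measures

In §§5–6 the hypotheses are those of Theorem 3. Anisotropy implies that $X$ is compact and that $\mathbf G(k)$ has no nontrivial unipotent elements.

### 5.1. Notation and standard facts

Decompose $\mathfrak g_v=\bigoplus_\lambda\mathfrak g^\lambda$ into eigenspaces of $\mathrm{ad}A$. The set of eigenvalues is symmetric about $0$ and contains $0$. Let $\Lambda$ be the largest eigenvalue and $\lambda_0$ the smallest positive one. Choose a Euclidean norm on $\mathfrak g$ for which the $\mathfrak g^\lambda$ and the other simple factors are mutually orthogonal. Let $\pi:\mathfrak g\to\mathfrak g^\Lambda$ be the orthogonal projection. Put
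$$\mathfrak u=\bigoplus_{\lambda>0}\mathfrak g^\lambda,\qquad U=\exp\mathfrak u,\qquad B(r)=\{\exp Z:Z\in\mathfrak u,\ |Z|<r\}.$$
The group $U$ acts freely on $X$, and $\exp\mathfrak g^\Lambda$ is central in $U$.

Fix $\rho>0$ so small that $B(\rho)^2\subset B(3\rho)$ and that $Z\mapsto\exp(Z)\cdot x$ is injective on $\{Z\in\mathfrak g:|Z|\le3e^\Lambda\rho\}$ for every $x$. Choose a finite Borel partition $\alpha$ of $X$ with two properties:

- any two points of an atom differ by some $\exp Z$ with $|Z|<\rho$;
- the $\delta$-neighbourhood of the boundary of $\alpha$ has measure $O(\delta)$.

A finite cover by small balls of generic radii generates such a partition. Put $\alpha_n=\bigvee_{i=0}^na^{-i}\alpha$. By induction on $i$ and injectivity,
$$y\in\alpha_n(x)\ \Longrightarrow\ y=\exp(Z)\cdot x\quad\text{with }|\mathrm{Ad}(a^i)Z|<\rho\text{ for }0\le i\le n. \tag{5.1}$$

A measurable partition is *subordinate to $U$* if, for almost every $x$, its atom at $x$ is $V\cdot x$ for a bounded neighbourhood $V$ of $1$ in $U$. Following [LS], let $\xi_0$ be the partition with atoms $\alpha(x)\cap B(\rho)\cdot x$, and put
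$$\xi=\bigvee_{n\ge0}a^n\xi_0,\qquad \xi(x)=V_x\cdot x,\qquad V_x\subset B(\rho).$$
By Borel–Cantelli, for almost every $x$ the distance from $a^{-n}\cdot x$ to the boundary of $\alpha$ is $\gg_xe^{-\lambda_0n}$ for all $n\ge0$. So $\xi$ is subordinate to $U$. The partitions $a^s\xi$ become coarser as $s$ increases.

We use the following properties of leafwise measures, from [EL2, §§6–7], in particular Theorems 6.3 and 7.6. There are an $a$-invariant conull set $X'$ and a measurable family $(\mu_x)_{x\in X'}$ of Radon measures on $U$, with $1\in\mathrm{supp}\,\mu_x$ and $\mu_x(B(\rho))=1$, such that:

- **(L1)** For a subordinate partition, the conditional measure on the atom $V\cdot x$ is the normalized image of $\mu_x|_V$, for almost every $x$. This characterizes the family almost everywhere.
- **(L2)** For $x\in X'$ we have $\mu_{a\cdot x}\propto a\mu_xa^{-1}$. If $u\in U$ and $x,u\cdot x\in X'$, then $\mu_x\propto\mu_{u\cdot x}\,u$.
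- **(L3)** The same family gives the leafwise measures of almost every $a$-ergodic component of $\mu$. A measure whose leafwise measures are almost all invariant under left translation by a fixed $u\in U$ is itself $u$-invariant.
- **(L4)** Put $B_n=a^nB(\rho)a^{-n}$. Then $n^{-1}\log\mu_x(B_n)\to h(x)$ almost everywhere, where $h(x)$ is the entropy of $a$ for the ergodic component at $x$.

We need (L4) at small scales. Put $\varphi(x)=\log\mu_x(B_1)\ge0$. By (L2),
$$\log\mu_x(B_n)=\sum_{i=0}^{n-1}\varphi(a^{-i}\cdot x),\qquad -\log\mu_x(B_{-n})=\sum_{i=1}^{n}\varphi(a^i\cdot x).$$
Forward and backward Birkhoff averages have the same limit, so
$$-n^{-1}\log\mu_x(B_{-n})\longrightarrow h(x)\qquad\text{almost everywhere}. \tag{5.2}$$

### 5.2. Hecke equivalent points

The next lemma is a form of the product structure used in [Li].

**Lemma 6.** *After shrinking $X'$, we have $\mu_x=\mu_y$ whenever $x,y\in X'$ and $x\sim y$.*

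*Proof.* For $s\in\mathbf G(\mathbb A_f)$ let $X_s=\mathbf G(k)\backslash\mathbf G(\mathbb A)/(K_f\cap sK_fs^{-1})$. It has two finite $G$-equivariant covering maps to $X$, namely $p_1[g,b]=[g,b]$ and $p_2[g,b]=[g,bs]$. Countably many $s$ suffice to write every equivalent pair as $(p_1z,p_2z)$.

Let $\sigma^i$ be the pullback of $\mu$ under $p_i$, and put $\sigma=\sigma^1+\sigma^2$. These are finite $a$-invariant measures. Since $U$ acts freely, subordinate partitions of $X$ lift to subordinate partitions of $X_s$ with the same conditional measures. By (L1), $\sigma^i_z=\mu_{p_iz}$ for $\sigma^i$-almost every $z$.

The measure $\sigma^i$ is absolutely continuous with respect to $\sigma$, so the two have the same ergodic component at $\sigma^i$-almost every point. By (L3), $\sigma_z=\mu_{p_iz}$ outside a $\sigma^i$-null set $N_i$. The sets $p_i(N_i)$ are $\mu$-null. Remove them and their $a$-translates from $X'$, for each of the countably many $s$. ∎

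### 5.3. Non-degeneracy of leafwise measures

**Lemma 7.** *For almost every $x$ the following holds. For every $r>0$ and every nonzero $w\in\mathfrak g_v$, there is $u\in B(r)\cap\mathrm{supp}\,\mu_x$ with $\pi(\mathrm{Ad}(u)w)\ne0$.*

*Proof.* Write $\mu_y^\xi$ for the conditional measure on $\xi(y)$. By (5.1), $\xi(y)\cap\alpha_n(y)\subset B_{-n}\cdot y$. By (L1) and (5.2), for almost every $y$,
$$\mu^\xi_y(\alpha_n(y))\le e^{-nh(y)+o(n)}.$$
By the Shannon–McMillan–Breiman theorem, $-n^{-1}\log\mu(\alpha_n(y))$ converges almost everywhere to the entropy of $\alpha$ for the ergodic component at $y$. That entropy is at most $h(y)$. Hence, for almost every $y$ and every $\epsilon>0$,
$$\mu_y^\xi(\alpha_n(y))\le e^{\epsilon n}\mu(\alpha_n(y))\qquad\text{for all large }n. \tag{5.3}$$

Fix $x=[g_0,b]$ at which (L1) holds for $\xi$, and such that $\mu^\xi_x$-almost every $y$ satisfies both (5.3) and $\mu_y^\xi=\mu_x^\xi$. Almost every $x$ has these properties. Suppose that the conclusion fails for some $r$ and $w$. Put
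$$J=(B(r)\cap\mathrm{supp}\,\mu_x)\cdot x,$$
so that $\mu_x^\xi(J)>0$.

Given $\epsilon>0$, let $E_n$ be the union of the atoms $P$ of $\alpha_n$ which meet $J$ and satisfy $\mu_x^\xi(P)\le e^{\epsilon n}\mu(P)$. By (5.3), $\mu_x^\xi$-almost every point of $J$ lies in $E_n$ for all large $n$. So for large $n$,
$$\mu(E_n)\ge e^{-\epsilon n}\mu_x^\xi(E_n)\ge\tfrac12\mu_x^\xi(J)\,e^{-\epsilon n}. \tag{5.4}$$

By (5.1), each point of $E_n$ is $g\cdot x$ with $g=\exp(Z)u$. Here $u\in B(r)\cap\mathrm{supp}\,\mu_x$, $|Z|<\rho$, and the $\mathfrak u$-component of $Z$ is $O(e^{-\lambda_0n})$. Let $Z^-$ be $Z$ minus this component. Then $\mathrm{Ad}(\exp Z^-)$ preserves $\bigoplus_{\lambda<\Lambda}\mathfrak g^\lambda$, and this space contains $\mathrm{Ad}(u)w$ by assumption. Therefore
$$|\pi(\mathrm{Ad}(g)w)|\ll e^{-\lambda_0n}.$$

Let $\beta$ be the real Killing form of $\mathfrak g_v$, and fix a nonzero $w^-\in\mathfrak g^{-\Lambda}$. It is $\beta$-orthogonal to $\mathfrak g^\lambda$ for $\lambda<\Lambda$. Write $g\cdot x=[g',b]$ with $g'=g_0g^{-1}$. Then $g'$ lies in a fixed compact set, and
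$$|\beta(\mathrm{Ad}(g_0)w,\mathrm{Ad}(g')w^-)|=|\beta(\mathrm{Ad}(g)w,w^-)|\ll e^{-\lambda_0n}.$$
The functional $M\mapsto\beta(\mathrm{Ad}(g_0)w,Mw^-)$ on $R_\infty$ is nonzero, because $R_\infty w^-=\mathfrak g_v$. Applying (NC) to its kernel gives $\mu(E_n)\ll e^{-c\lambda_0n}$. For $\epsilon<c\lambda_0$ this contradicts (5.4). ∎

## 6. Proof of Theorem 3

### 6.1. Shearing

For $x\in X'$ put
$$I_x=\{Z\in\mathfrak g^\Lambda:\ \mu_x\exp(Z)\propto\mu_x\}.$$
This is a closed subgroup of $\mathfrak g^\Lambda$. By (L2), $I_{a\cdot x}=e^\Lambda I_x$. Since $\exp\mathfrak g^\Lambda$ is central in $U$, we also have $I_{u\cdot x}=I_x$ whenever $x,u\cdot x\in X'$.

**Proposition 8.** *We have $I_x\ne0$ almost everywhere.*

*Proof.* Suppose that $X_0=\{x\in X':I_x=0\}$ has positive measure. Let $\Lambda'\ge0$ be the second largest eigenvalue of $\mathrm{ad}A$. Put
$$\vartheta=1-\Lambda'/\Lambda\in(0,1],\qquad\epsilon_0=\vartheta/100.$$
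Let $\epsilon>0$ be sufficiently small in terms of $\epsilon_0$ and $\mu(X_0)$.

**Step 1: good sets.** Choose $r\le\rho$ so that $B(r)\subset V_z$ outside a set of measure $\epsilon/2$. By Lemma 7, the quadratic form
$$w\longmapsto\int_{B(r)}|\pi(\mathrm{Ad}(u)w)|^2\,d\mu_z(u)$$
on $\mathfrak g_v$ is positive definite for almost every $z$. The integrand is $O(|w|^2)$, and $\mu_z(B(r))\le1$. So there are $\eta>0$ and $\Omega_1\subset X'$, with $\mu(\Omega_1)>1-\epsilon$, such that every $z\in\Omega_1$ satisfies $B(r)\subset V_z$ and
$$\mu_z\{u\in B(r):|\pi(\mathrm{Ad}(u)w)|\ge\eta|w|\}\ge\eta\qquad\text{for all }w\in\mathfrak g_v. \tag{6.1}$$

By Lusin's theorem choose a compact $K\subset X'$, with $\mu(X\setminus K)<\epsilon\eta/2$, on which $1_{X_0}$ and $x\mapsto\mu_x$ are continuous. Here Radon measures carry the vague topology.

Let $\Omega_2$ be the set of $x\in X'$ such that, for every integer $s\ge0$, the point $z=a^{-s}\cdot x$ satisfies
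$$\mu_z\{u\in V_z:\ a^su\cdot z\notin K\}<\eta/2. \tag{6.2}$$
Since $\mu_z(V_z)\le1$, the left side is almost everywhere at most $\mathbb E(1_{X\setminus K}\mid a^s\xi)(x)$. These conditional expectations form a reverse martingale. Doob's maximal inequality gives $\mu(\Omega_2)>1-\epsilon$.

Put $\Omega=\Omega_1\cap\Omega_2$. Let $X_1$ be the set of $x\in X_0$ such that
$$\#\{n\in\mathbb Z:|n|\le m,\ a^n\cdot x\notin\Omega\}\le\epsilon_0(2m+1)\qquad\text{for all }m\ge0. \tag{6.3}$$
By the maximal ergodic theorem and the choice of $\epsilon$, we have $\mu(X_1)>0$.

**Step 2: nearby points.** By (Rec), there are distinct $x\sim y$ in $X_1$ with $y=\exp(Z)\cdot x$ and $|Z|$ arbitrarily small. If $x=[g,b]$, then $g\exp(-Z)g^{-1}$ is a nontrivial element of $\mathbf G(k)$. Its image in $G_v$ is therefore not unipotent. So the $\mathfrak g_v$-component $w=\sum_\lambda w_\lambda$ of $Z$ does not lie in $\mathfrak g^\Lambda$.

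**Step 3: choice of times.** For real $T\ge0$ define
$$s(T)=\frac1\Lambda\min_{\lambda:\,w_\lambda\ne0}\big(\lambda T-\log|w_\lambda|\big).$$
Then
$$|\mathrm{Ad}(a^{-T})w|\asymp e^{-\Lambda s(T)}. \tag{6.4}$$
The function $s$ is concave and piecewise linear, with slopes among the numbers $\lambda/\Lambda$. Since $w\notin\mathfrak g^\Lambda$, there is a finite $T_0\ge0$ such that the slope is $1$ before $T_0$ and lies in $[-1,1-\vartheta]$ after $T_0$. Put
$$N=s(T_0)=s(0)+T_0.$$
As $Z\to0$ we have $s(0)\to\infty$. So $N\ge T_0$ and $N\to\infty$.

Consider the integers $T\in[T_0,T_0+N/2]$. There are at least $N/2-1$ of them, and each satisfies $N/2\le s(T)\le3N/2$. Put $\tau(T)=\lfloor s(T)\rfloor-T$. Both $-T$ and $\tau(T)$ lie in $[-2N,2N]$. The function $s(T)-T$ decreases at rate at least $\vartheta$ on this interval, so $\tau$ takes each value at most $1+1/\vartheta$ times.

By (6.3), the number of these $T$ for which one of the four points
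$$a^{-T}\cdot x,\qquad a^{-T}\cdot y,\qquad a^{\tau(T)}\cdot x,\qquad a^{\tau(T)}\cdot y$$
lies outside $\Omega$ is at most
$$2(2+1/\vartheta)\,\epsilon_0\,(4N+1)\le 3N/10.$$
For large $N$ we can therefore choose $T$ so that all four points lie in $\Omega$. Put $s=\lfloor s(T)\rfloor$.

**Step 4: divergence.** Put $z=a^{-T}\cdot x$, $z'=a^{-T}\cdot y$ and $\tilde w=\mathrm{Ad}(a^{-T})w$. By Lemma 6, $\mu_z=\mu_{z'}$. Both $z$ and $z'$ lie in $\Omega_1$, so $B(r)\subset V_z\cap V_{z'}$. Both $a^s\cdot z$ and $a^s\cdot z'$ lie in $\Omega_2$. By (6.1) and two applications of (6.2), there is $u\in B(r)$ such that
$$|\pi(\mathrm{Ad}(u)\tilde w)|\ge\eta|\tilde w|,\qquad x^*:=a^su\cdot z\in K,\qquad y^*:=a^su\cdot z'\in K.$$

We have $x^*\sim y^*$, so $\mu_{x^*}=\mu_{y^*}$. The point $x^*$ lies on the $U$-orbit of $a^{s-T}\cdot x$, so $x^*\in X_0$. Finally, $y^*=\exp(Z^*)\cdot x^*$, where
$$Z^*=\mathrm{Ad}(a^su)\tilde w+(Z-w).$$
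By (6.4),
$$\eta\ll|\pi Z^*|\ll1,\qquad |Z^*-\pi Z^*|\ll e^{-(\Lambda-\Lambda')s}+|Z|.$$

Now let $Z\to0$. Then $s\ge N/2-1\to\infty$. Passing to a subsequence, we obtain $x_\infty\in K\cap X_0$ and a nonzero $Z_\infty\in\mathfrak g^\Lambda$ such that $y_\infty=\exp(Z_\infty)\cdot x_\infty$ lies in $K$ and $\mu_{y_\infty}=\mu_{x_\infty}$. By (L2), $Z_\infty\in I_{x_\infty}$. This contradicts $x_\infty\in X_0$. ∎

### 6.2. Unipotent invariance

By Poincaré recurrence, a measurable function $X\to[0,\infty]$ which $a$ multiplies by a constant different from $1$ equals $0$ or $\infty$ almost everywhere. We apply this twice.

First, the distance from $0$ to $I_x\setminus I_x^\circ$ is positive, and $a$ multiplies it by $e^\Lambda$. So it is infinite, and $I_x$ is a vector subspace for almost every $x$. In particular, $I_{a\cdot x}=I_x$.

Second, write $\mu_x\exp(Z)=e^{\chi_x(Z)}\mu_x$ for $Z\in I_x$. Then $\chi_x$ is a linear functional, and $a$ multiplies its norm by $e^{-\Lambda}$. So $\chi_x=0$ almost everywhere.

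Choose a unit vector $Z_x\in I_x$ as a Borel function of the subspace $I_x$. It is constant on almost every $a$-ergodic component. By (L3), that component is invariant under $\exp(\mathbb RZ_x)$.

### 6.3. Conclusion

By real approximation, $X$ is a finite disjoint union of spaces $\Gamma_i\backslash G^\circ$, embedded by $g\mapsto[g,b_i]$. We use two theorems of Ratner.

- Every orbit of a unipotent one-parameter subgroup on $\Gamma_i\backslash G^\circ$ equidistributes in a closed orbit of a closed connected subgroup containing it. The limit is the invariant probability measure on that orbit, and it is ergodic for the flow [Ra2].
- There are only countably many closed connected subgroups $H\subset G^\circ$ such that $H\cap\Gamma_i$ is a lattice in $H$ and some unipotent one-parameter subgroup of $H$ acts ergodically on the quotient [Ra1, Theorem 1.1].

Let $m_x$ be the limiting measure of the orbit $\exp(tZ_x)\cdot x$, and let $\mathfrak l_x$ be the Lie algebra of its stabilizer. These depend measurably on $x$. By §6.2,
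$$\mu=\int m_x\,d\mu(x).$$

Since $a$ normalizes $\exp(\mathbb RZ_x)$, we have $\mathfrak l_{a\cdot x}=\mathrm{Ad}(a)\mathfrak l_x$. The map $\mathrm{Ad}(a)$ is diagonalizable with positive eigenvalues, so each of its forward orbits in a Grassmannian converges to a fixed point. By Poincaré recurrence, $\mathfrak l_x$ is itself fixed for almost every $x$. Thus $A$ lies in the normalizer $\mathfrak n(\mathfrak l_x)$.

For $x=[g,b_i]$, the algebra $\mathfrak l=\mathrm{Ad}(g)\mathfrak l_x$ belongs to a fixed countable set, and $\mathrm{Ad}(g)$ lies in
$$W_{\mathfrak l}=\{M\in R_\infty:\ MA\in\mathfrak n(\mathfrak l)\}.$$
Since $R_\infty A=\mathfrak g_v$, this subspace is proper unless $\mathfrak g_v\subset\mathfrak n(\mathfrak l)$. By (NC), each proper $W_{\mathfrak l}$ accounts for a null set of $x$. Hence $\mathfrak g_v$ normalizes $\mathfrak l_x$ almost everywhere.

Then $\mathfrak l_x\cap\mathfrak g_v$ is an ideal of the simple Lie algebra $\mathfrak g_v$, and it contains $Z_x\ne0$. So $\mathfrak g_v\subset\mathfrak l_x$. It follows that $\mu$ is $G_v^\circ$-invariant.

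Write $G^\circ=G_v^\circ\times G'$. The lift to $G^\circ$ of $\mu|_{\Gamma_i\backslash G^\circ}$ is the product of Haar measure on $G_v^\circ$ with a Radon measure on $G'$. The latter is invariant under the projection of $\Gamma_i$ to $G'$. Since $G_v$ is non-compact, strong approximation for the simply connected cover [PR, Theorem 7.12] shows that this projection is dense. So the lift is a multiple of Haar measure on $G^\circ$. This proves Theorem 3. ∎

## 7. Proof of Theorem 1

We need a microlocal lift that is compatible with the Hecke operators and invariant under a flow in a single factor. The following construction is a variant of those in [SV1, Si].

Let $\mathfrak g=\mathfrak k\oplus\mathfrak s$ be the Cartan decomposition, with $\mathfrak s=\bigoplus_v\mathfrak s_v$. In this section we use the inner product given by the Killing form and the Cartan involution. Choose an orthonormal basis $(Z_l)$ adapted to these decompositions and to the factors $\mathfrak g_v$. View it as a frame of vector fields on $X$, so that $T^*X=X\times\mathfrak g$.

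Pass to a subsequence along which $|\psi_j|^2d\mathrm{vol}$ converges. Write $-\Delta_v\psi_j=\lambda_{j,v}\psi_j$ and $\hbar_j^{-2}=\sum_v\lambda_{j,v}$. After passing to a further subsequence, there is a place $v$ with
$$\hbar_j^2\lambda_{j,v}\longrightarrow c_v>0.$$

As functions on $X$, the $\psi_j$ are annihilated by $\mathfrak k$. They therefore satisfy the elliptic equation $-\hbar_j^2\sum_lZ_l^2\psi_j=\psi_j$. Along a further subsequence they have a semiclassical measure [Zw, Chs. 5 and 14]. This is a probability measure $m$ on $X\times\{\zeta\in\mathfrak g:|\zeta|=1\}$ such that
$$\langle\mathcal D\psi_j,\psi_j\rangle\longrightarrow\int\sigma(\mathcal D)\,dm$$
for every semiclassical differential operator $\mathcal D$ with principal symbol $\sigma(\mathcal D)$.

The equations satisfied by $\psi_j$ show that $\zeta\in\mathfrak s$ and $|\zeta_v|^2=c_v$ on the support of $m$. Disintegrate $m$ over the variable $\zeta$:
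$$m=\int m^\zeta\otimes\delta_\zeta\ d\nu(\zeta),$$
where the $m^\zeta$ are probability measures on $X$. For a polynomial $P$ on $\mathfrak g$, let $P_j$ be the operator obtained by substituting $-i\hbar_jZ_l$ for the coordinates, in some fixed order.

**Almost every $m^\zeta$ lies in $\mathcal M$.** The Hecke operators commute with $G$, so $P_j\psi_j$ is either zero or a Hecke eigenfunction. Also
$$|P_j\psi_j|^2dx\longrightarrow\int|P(\zeta)|^2\,m^\zeta\,d\nu(\zeta).$$
Whenever the limit is nonzero, its normalization lies in $\mathcal M$. Polynomials are dense in $L^2(\nu)$ and $\mathcal M$ is closed, so the same holds when $P$ is the indicator function of a ball. The differentiation theorem for Radon measures then gives $m^\zeta\in\mathcal M$ for $\nu$-almost every $\zeta$.

**Almost every $m^\zeta$ is invariant under $\exp(\mathbb R\zeta_v)$.** Let $\mathcal C_v=\sum_{Z_l\in\mathfrak g_v}\varepsilon_lZ_l^2$ be the Casimir operator of $\mathfrak g_v$, with $\varepsilon_l=1$ on $\mathfrak s$ and $\varepsilon_l=-1$ on $\mathfrak k$. It is symmetric, it commutes with $P_j$, and $\mathcal C_v\psi_j=-\lambda_{j,v}\psi_j$. Hence, for $F\in C^\infty(X)$,
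$$\langle[\mathcal C_v,F]P_j\psi_j,\psi_j\rangle=0,\qquad [\mathcal C_v,F]=(\mathcal C_vF)+2\sum_{Z_l\in\mathfrak g_v}\varepsilon_l(Z_lF)Z_l.$$
Multiply by $\hbar_j$ and let $j\to\infty$. This gives
$$\int P(\zeta)\Big(\int_X\zeta_vF\,dm^\zeta\Big)d\nu(\zeta)=0,$$
where $\zeta_vF$ is the derivative of $F$ along $\zeta_v$. Let $P$ range over all polynomials, and $F$ over a countable $C^1$-dense set. We find that, for almost every $\zeta$, we have $\int\zeta_vF\,dm^\zeta=0$ for all smooth $F$. This is the asserted invariance.

The element $\zeta_v\in\mathfrak s_v$ is nonzero, and $\mathrm{ad}\,\zeta_v$ is diagonalizable over $\mathbb R$. By Theorems 2 and 3, almost every $m^\zeta$ is $G^\circ$-invariant. Hence so is
$$\lim_j|\psi_j|^2dx=\int m^\zeta\,d\nu(\zeta).$$
Its image on $Y$ is a constant multiple of $d\mathrm{vol}$ on each component. If $Y$ is connected, every subsequential limit equals $d\mathrm{vol}$, so the whole sequence converges. ∎
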